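\documentclass[11pt,a4paper]{article}
\usepackage{times}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,latexsym,theorem}
\usepackage[T1]{fontenc}

\theoremstyle{change}
{\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{rem}[thm]{Remark.}
\newtheorem{prop}[thm]{Proposition.}
\newtheorem{cor}[thm]{Corollary.}}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{{\overline{\QQ}}}
\newcommand{\Zbar}{{\overline{\ZZ}}}
\newcommand{\Fbar}{{\overline{\FF}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{tr}}
\newcommand{\pf}{{\bf Proof. }}
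\newcommand{\qed}{\hspace*{.5cm}\hfill$\Box$}

\begin{document}

\title{Controlling the exponent in Galois realisations of $\PSL_2(\FF_{l^r})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite field $\FF$ and every prime $t$ we find extensions
$\FF'/\FF$ of arbitrarily large degree prime to $t$ such that
$\PSL_2(\FF')$ is a Galois group over $\QQ$. In particular, in each
characteristic $l$ the group $\PSL_2(\FF_{l^r})$ occurs for infinitely many
odd $r$, with only two ramified finite primes. We also show that for
infinitely many $r$ it is the Galois group of at least $r^{0.7}$ linearly
disjoint extensions of $\QQ$.
\end{abstract}

\section{Introduction}

The main result of this article is the following.

\begin{thm}\label{main}
Let $l$ and $t$ be primes, possibly equal, and let $m$ and $s$ be positive
integers. There is a set $T$ of primes of positive density with the
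following property. For each $q\in T$, some modular representation
$$\rhobar:G_\QQ\to\GL_2(\Fbar_l)$$
has projective image $\PSL_2(\FF_{l^{mk}})$, where $k>s$ and $t\nmid k$,
and is unramified outside $\{\infty,l,q\}$. In the one case where $l=3$ and
$t$ is odd, ramification at $2$ is allowed as well.
\end{thm}

Thus the $t$-adic valuation of the exponent can be prescribed exactly. The
choice $m=1$, $t=2$ gives the first corollary.

\begin{cor}\label{corodd}
For every prime $l$ there are infinitely many odd $r$ such that
$\PSL_2(\FF_{l^r})$ is the Galois group of an extension of $\QQ$ in which at
most two finite primes ramify. This includes the groups $\SL_2(\FF_{2^r})$.
\qed
\end{cor}

Letting $t$ vary gives the second.

\begin{cor}\label{corgcd}
Let $\FF$ be a finite field and $s$ a positive integer. The degrees
$[\FF':\FF]>s$ for which $\PSL_2(\FF')$ is a Galois group over $\QQ$ have
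greatest common divisor $1$. \qed
\end{cor}

The same method also produces many fields with one and the same group.

\begin{thm}\label{many}
Let $l$ be a prime and $m$ a positive integer. For infinitely many multiples
$r$ of $m$ there are at least $r^{0.7}$ linearly disjoint Galois extensions
of $\QQ$ with group $\PSL_2(\FF_{l^r})$. For these $r$, the direct power
$\PSL_2(\FF_{l^r})^n$ is a Galois group over $\QQ$ whenever $n\le r^{0.7}$.
\end{thm}

Theorem~\ref{main} with $t=2$ contains the theorem of Wiese~\cite{W}, which
has the same ramification and asserts only that the exponent is large. The
exponents constructed there are always even. Dieulefait~\cite{D} obtained
large exponents from towers of increasing wild ramification. Khare, Larsen
and Savin~\cite{KLS} treated symplectic groups, with exponent divisible by a
given integer. These arguments force divisors into the exponent, but they do
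not keep any prime out of it. We know of no earlier result giving infinitely
many odd exponents in a fixed characteristic.

Exact exponents are known when the characteristic varies. Dieulefait and
Wiese~\cite{DW} realised $\PSL_2(\FF_{l^r})$, for each fixed $r$, for a
positive density of primes $l$. Zywina (\cite{Z1}, \cite{Z2}) settled $r=1$,
and $r=3$ for odd $l\equiv\pm2,\pm3,\pm4,\pm6\bmod 13$.

We bound the exponent from both sides with respect to divisibility. An
element of large order in an inertia group supplies a divisor. This idea is
taken from~\cite{W}, where it is adapted from Khare and
Wintenberger~\cite{KW}. To get a multiple, we let a Frobenius element at $l$
permute the newforms in a space of dimension prime to $t$, and we choose an
orbit of length prime to $t$. As we cannot tell which orbit this is, small
images have to be excluded for all the candidates. In the main case we do so
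by combining Ribet's construction of unramified extensions~\cite{R1} with a
theorem of Washington~\cite{Wa}. For odd $l$ and odd exponents we use forms
of weight~$3$; odd weight serves the same purpose in~\cite{Z2}. The counting
in the proof of Theorem~\ref{many} is modelled on Erd\H{o}s' construction of
popular values of Euler's function~\cite{Er}.

The inverse Galois problem for $\PSL_2(\FF)$ asks for $\FF'=\FF$. We do not
prove this; see Remark~\ref{limit}.

\subsection*{Notations}

The prime $l$ is fixed, as are embeddings of $\Qbar$ into $\mathbb{C}$ and
into each $\Qbar_v$. They determine a complex conjugation $c\in G_\QQ$ and
decomposition and inertia groups $D_v\supset I_v$. Frobenius elements are
arithmetic, and $\phi\in D_l$ denotes a fixed one at $l$. Congruences between
algebraic integers are taken modulo the maximal ideal of $\Zbar_l$. We write
$\omega$ for the mod~$l$ cyclotomic character. A Dirichlet character $\chi$ is
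also viewed as a character of $G_\QQ$, its reduction is denoted by the same
letter, and $\chi_q$ is its component at $q$.

For a normalised newform $f\in S_w(N,\chi)$ with coefficients $a_n$, let
$\rho_f$ be its $l$-adic representation. At a prime $v\nmid Nl$ it is
unramified, and $\Frob_v$ has trace $a_v$ and determinant $\chi(v)v^{w-1}$.
The semisimplified reduction is $\rhobar_f$, and
$H_f\subset\PGL_2(\Fbar_l)$ is the projective image of $\rhobar_f$. Finally,
$\psi(N)=N\prod_{v\mid N}(1+1/v)$.

\section{On Galois representations}

We begin with the group theory (see \cite{Hu}, II.8.27).

\begin{prop}[Dickson]\label{dickson}
A finite subgroup of $\PGL_2(\Fbar_l)$ fixes a point of the projective line,
or is dihedral, or is isomorphic to $A_4$, $S_4$ or $A_5$, or is conjugate to
$\PSL_2(\FF_{l^r})$ or $\PGL_2(\FF_{l^r})$ for some $r$. \qed
\end{prop}

In the last case we call the group \emph{large of degree $r$}. Put
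$u(g)=\Tr(g)^2/\det(g)$; this is a class function on $\PGL_2(\Fbar_l)$.

\begin{lem}\label{group}
Let $H$ be a finite subgroup of $\PGL_2(\Fbar_l)$.
\begin{enumerate}[(a)]
\item Suppose that $H$ has no fixed point, is not dihedral, and has an element
of order $n\ge7$ with $l\nmid n$. Then $H$ is large, and its degree $r$
satisfies $l^r\equiv\pm1\bmod n$.
\item If $H$ is large of degree $r$, then $u(H)$ generates $\FF_{l^r}$. If
moreover all elements of $u(H)$ are squares in an extension of $\FF_{l^r}$ of
odd degree, then $H$ is conjugate to $\PSL_2(\FF_{l^r})$.
\item An element of order $n$ in $\PGL_2(\FF_{l^r})$ lies in
$\PSL_2(\FF_{l^r})$ if $n$ is odd, and also if $n>2$ and $2n\mid l^r-1$.
\end{enumerate}
\end{lem}

\pf
An element of $\PGL_2(\FF_{l^r})$ of order prime to $l$ lies in a cyclic
subgroup of order $l^r-1$ or $l^r+1$. With Proposition~\ref{dickson} this
gives~(a). In the second case of~(c) the cyclic subgroup must have order
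$l^r-1$. So in both cases the element is a square, which proves~(c).

The set $u(\PSL_2(\FF_{l^r}))$ is the set of squares in $\FF_{l^r}$, and it
generates that field. On the other hand, $u(\PGL_2(\FF_{l^r}))=\FF_{l^r}$.
Part~(b) follows, because a non-square stays a non-square in an extension of
odd degree, and because the two groups coincide for $l=2$.
\qed
\medskip

Next we list the properties of $\rho_f$ that will be needed. For~(a) see
\cite{R2}, for~(b) see \cite{Ca}, and for~(c) and~(d) see \cite{Ed},
Theorems~2.5 and~2.6, and \cite{Wl}, Theorem~2.

\begin{prop}\label{local}
Let $f\in S_w(N,\chi)$ be a newform with $l\nmid N$ and $2\le w\le l+1$.
\begin{enumerate}[(a)]
\item The representation $\rho_f$ is irreducible. The coefficient field of $f$
is totally real or CM, and $c(a_v)=\chi(v)^{-1}a_v$ for all primes $v\nmid N$.
\item The conductor of $\rho_f$ away from $l$ is $N$. If a prime $q$ divides
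$N$ and the conductor of $\chi$ to the same positive power, then
$\rho_f|_{D_q}$ is a sum of two characters and
$\rho_f|_{I_q}\cong1\oplus\chi_q$.
\item If $a_l\equiv0$, then $\rhobar_f|_{D_l}$ is irreducible, and $I_l$ acts
by the $(w-1)$-th powers of the two fundamental characters of level~$2$.
\item If $a_l\not\equiv0$, then $\rho_f|_{D_l}$ has an unramified
one-dimensional quotient, on which $\Frob_l$ acts by a unit congruent to
$a_l$. \qed
\end{enumerate}
\end{prop}

\begin{lem}\label{quad}
Let $f$ be as in Proposition~\ref{local}.
\begin{enumerate}[(a)]
\item Let $q$ be as in part~(b) of that proposition, with $\chi_q$ of order
$n>2$ and $l\nmid n$. Then the image of $I_q$ in $H_f$ is cyclic of order $n$.
If $H_f$ is dihedral, then $q$ splits in the quadratic field fixed by its
cyclic subgroup of index~$2$.
\item If $l\ge5$, $w=2$ and $H_f=\PGL_2(\FF_{l^r})$ with $r$ even, then the
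image of $I_l$ lies in $\PSL_2(\FF_{l^r})$.
\end{enumerate}
\end{lem}

\pf
(a) The first claim is clear. The image of $D_q$ is abelian and contains an
element of order greater than $2$. In a dihedral group, such a subgroup lies
in the cyclic subgroup of index~$2$.

(b) By Proposition~\ref{local}(c),(d), the image of $I_l$ is generated by an
$l$-group and an element of order $l-1$ or $l+1$. Both numbers exceed $2$, and
$2(l\pm1)$ divides $l^2-1$. So Lemma~\ref{group}(c) applies.
\qed
\medskip

Newforms will be counted with the following case of the formula in~\cite{CO}.

\begin{prop}[Cohen, Oesterl\'e]\label{dim}
Let $w\ge2$ and let $\chi\ne1$ be a character modulo $M$ with
$\chi(-1)=(-1)^w$. If neither $x^2+1$ nor $x^2+x+1$ has a root modulo $M$,
then
$$\dim S_w(M,\chi)=\frac{w-1}{12}\,\psi(M)-\frac12\prod_{v\mid M}\lambda_v,$$
where $\lambda_v$ depends only on the powers of $v$ in $M$ and in the
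conductor of $\chi$. If these powers agree, then $\lambda_v=2$. If $\chi$ is
unramified at $v$ and the exponent of $v$ in $M$ is $1$, $2$ or $3$, then
$\lambda_v$ is $2$, $v+1$ or $2v$, respectively. \qed
\end{prop}

\begin{cor}\label{count}
\begin{enumerate}[(a)]
\item Let $q\equiv-1\bmod12$ be prime, $a\ge1$, $w\ge2$, and let $\chi$ be
primitive modulo $q^a$ with $\chi(-1)=(-1)^w$. The number of newforms in
$S_w(q^a,\chi)$ is
$$(w-1)\,q^{a-1}\,\frac{q+1}{12}-1.$$
\item Let $\chi\neq1$ be even and primitive modulo $N$, and let $b\nmid N$ be a
prime such that neither $x^2+1$ nor $x^2+x+1$ has a root modulo $bN$. The
number of newforms of weight $2$, level $b^3N$ and character $\chi$ is
$(b-1)^2(b+1)\psi(N)/12$.
\end{enumerate}
\end{cor}

\pf
In~(a) there are no oldforms. In~(b) the number is $d_3-2d_2+d_1$, where
$d_i=\dim S_2(b^iN,\chi)$. We have
$\psi(b^3)-2\psi(b^2)+\psi(b)=(b-1)^2(b+1)$ and $2b-2(b+1)+2=0$.
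\qed
\medskip

We now give conditions under which every newform in one of these spaces has
large image. For the first family we use the main theorem of~\cite{Wa}.

\begin{thm}[Washington]\label{wash}
Let $q\ne l$ be a prime. In the cyclotomic $\ZZ_q$-extension of an abelian
number field, the $l$-parts of the class numbers of the finite layers are
bounded. \qed
\end{thm}

\begin{prop}\label{tower}
Let $q\equiv-1\bmod 8l$ be a prime and $w\in\{2,3\}$. For all sufficiently
large $a$ the following holds. If $\chi$ is primitive modulo $q^a$ and of
order prime to $l$, then for every newform $f\in S_w(q^a,\chi)$ the
representation $\rhobar_f$ is irreducible and $H_f$ is not dihedral.
\end{prop}

\pf
Let $F_a=\QQ(\zeta_{lq^a})$, and let $C_a$ be the $l$-part of its class group.
For $a\ge2$ the natural map $C_{a-1}\to C_a$ is injective, because
$[F_a:F_{a-1}]=q$. By Theorem~\ref{wash} it is bijective for large $a$, and
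then $\Gal(F_a/F_{a-1})$ acts trivially on $C_a$. The order of $\chi$ is
divisible by $q^{a-1}$, and $l$ has infinite order in $\ZZ_q^\times$. So for
large $a$ the order of $\chi(l)$ exceeds $l$.

Suppose that $\rhobar_f=\alpha\oplus\beta$. By Proposition~\ref{local}(c),(d),
we may assume that $\alpha|_{D_l}$ is the reduction of an unramified quotient
of $\rho_f|_{D_l}$. By Proposition~\ref{local}(b), one of $\alpha$ and
$\alpha\chi^{-1}$ is then unramified at every prime, hence trivial. Therefore
$$\alpha\beta^{-1}=\chi^{\pm1}\omega^{1-w}.$$
This character is non-trivial on $D_l$ and on $\Gal(F_a/F_{a-1})$.

As $\rho_f$ is irreducible, Ribet's lemma (\cite{R1}, Proposition~2.1) gives a
stable lattice whose reduction $V$ is a non-split extension with subobject
$\alpha$ and quotient $\beta$. The kernel of the unramified quotient of
$\rho_f|_{D_l}$ yields a line in $V$ on which $D_l$ acts by $\beta$. Since
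$\alpha\neq\beta$ on $D_l$, the restriction of $V$ to $D_l$ is split. The
group $I_q$ acts on $V$ through a group of order prime to $l$.

The group $G_{F_a}$ acts unipotently on $V$, through a homomorphism
$h:G_{F_a}\to\Fbar_l$. By the last paragraph $h$ is unramified everywhere, so
it factors through $C_a$. It is non-zero: otherwise $G_\QQ$ would act on $V$
through an abelian group, and $V$ would split because $\alpha\ne\beta$.
Finally, $h(\sigma x)=\alpha\beta^{-1}(\sigma)h(x)$ for
$\sigma\in\Gal(F_a/\QQ)$ and $x\in C_a$. Thus $\Gal(F_a/F_{a-1})$ acts
non-trivially on $C_a$. This contradiction proves irreducibility.

Suppose now that $H_f$ is dihedral, with associated quadratic field $K$. By
Lemma~\ref{quad}(a), $q$ splits in $K$. Hence $K$ is ramified at no finite
prime other than $l$, and its conductor divides $8l$. As $q\equiv-1\bmod8l$
splits, $K$ is real. The cyclic subgroup of index $2$ in $H_f$ has order
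divisible by $q^{a-1}$. So $K$ has a cyclic extension of degree $q^{a-1}$,
unramified outside $lq$, on whose Galois group $\Gal(K/\QQ)$ acts by
inversion.

Let $\mathcal G$ be the Galois group of the maximal abelian pro-$q$ extension
of $K$ unramified outside $lq$. By class field theory, $\mathcal G$ agrees up
to finite groups with the quotient of $(\mathcal O_K\otimes\ZZ_q)^\times$ by
the closure of $\mathcal O_K^\times$. The minus part of the local units has
$\ZZ_q$-rank one, and it contains the square of a fundamental unit, which has
infinite order. Hence the minus part of $\mathcal G$ is finite. There are only
finitely many possible $K$, so $a$ is bounded.
\qed
\medskip

For the second family, and for the rest of the article, we put $b=2$ if $l$
is odd and $b=3$ if $l=2$.

\begin{prop}\label{cube}
Let $m$ be even and let $p\ge7$ be a prime modulo which $l$ has order $2m$.
Let $N$ be prime to $bl$, and let $\chi$ be primitive modulo $N$, of order
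divisible by $p$ and prime to $2l$. If $l=2$, assume that the prime divisors
of $N$ generate $(\ZZ/24\ZZ)^\times$. Then for every newform $f$ of weight
$2$, level $b^3N$ and character $\chi$, the group $H_f$ is conjugate to
$\PSL_2(\FF_{l^r})$ for some multiple $r$ of $m$.
\end{prop}

\pf
The representation $\rho_f|_{D_b}$ has unramified determinant and conductor
exponent $3$. If it were reducible, the exponent would be even or equal to
$1$. If it were induced from the unramified quadratic extension, the exponent
would be even. Hence it is irreducible, and remains so on $I_b$.

Let $l=2$. The wild inertia group at $3$ acts in $\rho_f$ by two characters of
$3$-power order. As $I_3$ acts irreducibly, they are distinct and are
interchanged by $I_3$. They stay distinct modulo $2$, so $\rhobar_f$ is
irreducible. If $H_f$ were dihedral, all prime divisors of $N$ would split in
the associated quadratic field, by Lemma~\ref{quad}(a). That field would have
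conductor dividing $24$, contrary to the assumption on $N$.

Let $l$ be odd. Suppose that $\rho_f|_{D_2}$ is induced from a character
$\theta$ of a ramified quadratic extension $E/\QQ_2$. The discriminant
exponent of $E$ is at least $2$, so $\theta$ has conductor exponent at most
$1$. The residue field being $\FF_2$, the character $\theta$ is unramified,
and its induction is reducible, which is absurd. The projective image of
$\rho_f|_{D_2}$ is thus a finite soluble group that is neither cyclic nor
dihedral, so it is $A_4$ or $S_4$. These groups have no non-trivial normal
subgroup of odd order, so reduction modulo $l$ is injective on them. A group
containing $A_4$ is not dihedral, and in odd characteristic it has no fixed
point on the projective line.

In both cases $H_f$ contains an element of order $p$, by
Lemma~\ref{quad}(a). By Lemma~\ref{group}(a) it is large of some degree $r$
with $l^{2r}\equiv1\bmod p$. Hence $m\mid r$, and $r$ is even.

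It remains to exclude $H_f=\PGL_2(\FF_{l^r})$ for odd $l$. Let $K$ be the
quadratic field that would be fixed by $\PSL_2(\FF_{l^r})$. It is unramified
at the primes dividing $N$, where inertia has odd order. The groups $A_4$ and
$S_4$ are generated by elements of order $3$ or $4$, and $8\mid l^r-1$. So $2$
splits in $K$, by Lemma~\ref{group}(c). If $l\ge5$, then $K$ is also
unramified at $l$ by Lemma~\ref{quad}(b), which is impossible. If $l=3$, then
$K=\QQ(\sqrt{-3})$, but $2$ is inert in this field.
\qed

\section{Proofs and remarks}

We first record how the size of a space of newforms restricts the degree of
the image.

\begin{lem}\label{orbit}
Let $\chi$ have order dividing $l^n-1$. Then $\phi^n$ permutes the newforms of
a given weight and level with character $\chi$. If $f$ lies in an orbit of
length $j$, the trace and determinant of $\rhobar_f$ take values in
$\FF_{l^{nj}}$. If in addition $H_f$ is large of degree $r$, then $r\mid nj$.
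When the number of newforms is prime to $t$, some orbit has length prime
to~$t$.
\end{lem}

\pf
The automorphism $\phi^n$ fixes the values of $\chi$, and $\phi^{nj}$ fixes
the coefficients of $f$. So all these numbers reduce into $\FF_{l^{nj}}$. Now
use Chebotarev's theorem and Lemma~\ref{group}(b). The last claim holds
because the orbit lengths add up to the number of newforms.
\qed
\medskip

We shall also use Zsigmondy's theorem: for each $n\ge7$ there is a prime $p$
modulo which $l$ has order $n$. Such a prime satisfies $p>n$.
\medskip

{\bf Proof of Theorem~\ref{main}.}
Multiply $m$ by a prime greater than $\max(s,t,6)$, and also by $2$ if $t$ is
odd. It is enough to treat this new $m$, without the condition $k>s$. So we
may assume that $m\ge7$, that $m>t$, and that $m$ is even if $t$ is odd. Put
$Q=l^m$. There are three cases.
\medskip

\emph{Case 1: $Q\not\equiv3\bmod4$, and $t=2$ or $l\ne3$.}
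Put $w=2$ if $m$ is even or $l=2$. Otherwise put $w=3$; then $t=2$ and
$l\equiv1\bmod4$. Choose a prime $p$ modulo which $l$ has order $m$. It does
not divide $24lt$. Let $T$ consist of the primes $q$ with
$$q\equiv1\bmod p,\qquad q\equiv-1\bmod24lt.$$
Let $q\in T$. By quadratic reciprocity $l$ is a square modulo $q$, and
$(q-1)/2$ is prime to $2t$. So the order of $l$ modulo any power of $q$ is
prime to $2t$.

Take $a\ge2$ as large as Proposition~\ref{tower} requires. Let $\chi$ be a
character modulo $q^a$ of order $pq^{a-1}$ if $w=2$, and of order $2pq^{a-1}$
if $w=3$. It is primitive and of order prime to $l$. Since $q\equiv3\bmod4$,
we have $\chi(-1)=(-1)^w$. By Corollary~\ref{count}(a), the number of newforms
in $S_w(q^a,\chi)$ is congruent to $-1$ modulo $t$.

Let $e$ be the order of $Q$ modulo $q^{a-1}$. The order of $\chi$ divides
$Q^e-1$. By Lemma~\ref{orbit}, some newform $f$ has an orbit under $\phi^{me}$
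of length $j$ prime to $t$. The group $H_f$ contains an element of order
$pq^{a-1}$. By Proposition~\ref{tower} and Lemma~\ref{group}(a) it is large,
of a degree $r$ with $l^r\equiv\pm1\bmod pq^{a-1}$. The sign is $+$, because
$l$ has odd order modulo $q$. Therefore
$$m\mid r\mid mej,$$
and $k=r/m$ is prime to $t$.

We check that $H_f$ is conjugate to $\PSL_2(\FF_{l^r})$. We may assume that
$l$ is odd. If $t$ is odd, then $l\ge5$, $w=2$ and $r$ is even. Were $H_f$
equal to $\PGL_2(\FF_{l^r})$, the quadratic field fixed by $\PSL_2(\FF_{l^r})$
would be unramified at $q$ and at $l$ by Lemma~\ref{quad}, which is
impossible.

If $t=2$, put $R=Q^{ej}$. The determinant $\chi\omega^{w-1}$ takes values in
the squares of $\FF_R$. For $w=2$ this holds because $\chi$ has odd order and
$m$ is even. For $w=3$ it holds because the order of $\chi$ is twice an odd
number and $R\equiv1\bmod4$. As the traces lie in $\FF_R$, the set $u(H_f)$
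consists of squares of $\FF_R$. The degree $[\FF_R:\FF_{l^r}]$ divides the odd
number $ej$, so Lemma~\ref{group}(b) applies.
\medskip

\emph{Case 2: $Q\equiv3\bmod4$.}
Here $l\equiv3\bmod4$, $m$ is odd and $t=2$. Choose a prime $p$ modulo which
$l$ has order $2m$, so that $Q\equiv-1\bmod4p$. Let $T$ consist of the primes
$q$ with
$$q\equiv1\bmod p,\qquad q\equiv-1\bmod24l,\qquad
l\text{ not a $p$-th power modulo }q.$$
The field $\QQ(\zeta_p,l^{1/p})$ is not abelian over $\QQ$ and has prime
degree over $\QQ(\zeta_p)$. It is therefore linearly disjoint from
$\QQ(\zeta_{24lp})$ over $\QQ(\zeta_p)$, and $T$ has positive density by
Chebotarev's theorem.

Let $q\in T$ and let $\chi$ be a character of order $2p$ modulo $q$. It is
odd, and $\chi(l)\not\equiv1$. The number of newforms in $S_3(q,\chi)$ is
$(q+1)/6-1$, which is odd. Both $c$ and $\phi^m$ send $\chi$ to $\chi^{-1}$,
so $c\phi^m$ permutes these newforms. Choose $f$ in an orbit of odd length
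$j$, and put $R=Q^j$. On a CM field, $c$ commutes with every embedding. Hence
$\phi^{mj}(a_v)=c(a_v)$, and Proposition~\ref{local}(a) gives
\begin{equation}\label{twist}
a_v^R\equiv\chi(v)^{-1}a_v\qquad\text{for all primes }v\ne q,
\text{ including }v=l.
\end{equation}

Suppose that $\rhobar_f$ is reducible. As in the proof of
Proposition~\ref{tower}, one of its constituents $\alpha$ equals $1$ or $\chi$
and satisfies $\alpha(\Frob_l)\equiv a_l$. Thus $a_l\equiv1$ or
$a_l\equiv\chi(l)$. Since $R\equiv-1\bmod2p$, either possibility
turns~\eqref{twist} into $\chi(l)\equiv1$, a contradiction. If $H_f$ were
dihedral, then $q$ would split in the associated quadratic field by
Lemma~\ref{quad}(a). That field would have to be $\QQ(\sqrt{-l})$, in which
$q\equiv-1\bmod l$ is inert. By Lemma~\ref{group}(a), $H_f$ is large of a
degree $r$ with $l^{2r}\equiv1\bmod p$. So $m\mid r$.

Let $v\nmid lq$ be a prime with $a_v\not\equiv0$. The value of $u$ at the
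image of $\Frob_v$ is the reduction of $u_v=a_v^2\chi(v)^{-1}v^{-2}$.
From~\eqref{twist} and $4p\mid R+1$ we obtain
$$u_v^{(R-1)/2}\equiv a_v^{R-1}\chi(v)^{-(R-1)/2}
\equiv\chi(v)^{-(R+1)/2}=1.$$
Hence $u(H_f)$ consists of squares of $\FF_R$. By Lemma~\ref{group}(b), $r$
divides the odd number $mj$, and $H_f$ is conjugate to $\PSL_2(\FF_{l^r})$.
\medskip

\emph{Case 3: $l=3$ and $t$ is odd.}
Here $m$ is even. Choose a prime $p$ modulo which $3$ has order $2m$, and let
$T$ consist of the primes $q\equiv3\bmod4$ with $q\equiv1\bmod pt$. For
$q\in T$ let $\chi$ have order $p$ modulo $q$. By Corollary~\ref{count}(b)
there are $(q+1)/4$ newforms of weight $2$, level $8q$ and character $\chi$.
This number is prime to $t$, so some $f$ has an orbit under $\phi^{2m}$ of
length $j$ prime to $t$. By Proposition~\ref{cube} and Lemma~\ref{orbit},
$H_f$ is conjugate to $\PSL_2(\FF_{l^r})$ with $m\mid r\mid2mj$. So $r/m$ is
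prime to $t$.
\medskip

In each case take $\rhobar=\rhobar_f$. The level is a power of $q$ in the
first two cases and is $8q$ in the third, which gives the asserted
ramification.
\qed
\medskip

For the second theorem we need Theorem~1 of~\cite{BH}.

\begin{thm}[Baker, Harman]\label{bh}
Let $\gamma=0.2961$. There is a constant $C$ such that, for large $z$, at
least $z/(\log z)^C$ primes $q\le z$ have the property that no prime factor of
$q-1$ exceeds $z^\gamma$. \qed
\end{thm}

{\bf Proof of Theorem~\ref{many}.}
Since $m$ may be replaced by any of its multiples, it suffices to find one
suitable $r$ for each even $m\ge4$. We shall construct far more fields than
there are possible exponents.

Choose a prime $p$ modulo which $l$ has order $2m$. Choose three primes
different from $l$, all congruent to $1$ modulo $p$, and congruent to $7$,
$11$ and $13$ modulo $24$, respectively. They generate $(\ZZ/24\ZZ)^\times$,
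and modulo the second one neither $x^2+1$ nor $x^2+x+1$ has a root. Let $N_0$
be their product, and fix a primitive character $\chi_0$ of order $p$ modulo
$N_0$.

Put $\varepsilon=0.001$ and let $z\to\infty$. For a prime $q$, let $n_q$ be
the largest divisor of $q-1$ prime to $2l$. Let $P$ be the set of the primes
in Theorem~\ref{bh} for which $n_q>2z^{1-\varepsilon}$. This condition removes
only $O(z^{1-\varepsilon}(\log z)^2)$ primes, so $|P|=z^{1-o(1)}$. For large
$z$, no element of $P$ divides $blN_0$. Put
$$j=\lfloor z^\gamma\rfloor,\qquad Y=z^j.$$
Let $L$ be the least common multiple of $p$ and the $n_q$ with $q\in P$, and
let $e$ be the order of $l$ modulo $L$. Then
$$\log e\le\log L\le\log p+\pi(z^\gamma)\log z=O(j),$$
so $e=Y^{o(1)}$.

Consider the pairs $(N,\chi)$ with $N=N_0q_1\cdots q_j$ for distinct
$q_i\in P$, and $\chi=\chi_0\chi_{q_1}\cdots\chi_{q_j}$, where $\chi_{q_i}$ is
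a non-trivial character modulo $q_i$ of order dividing $n_{q_i}$. Their number
is at least
$$\binom{|P|}{j}z^{(1-\varepsilon)j}
\ge\Bigl(\frac{|P|}{j}\Bigr)^{j}z^{(1-\varepsilon)j}
=Y^{2-\gamma-\varepsilon-o(1)}.$$
For each pair, the number of newforms of weight $2$, level $b^3N$ and
character $\chi$ is positive and at most $Y^{1+o(1)}$, by
Corollary~\ref{count}(b). Choose one of them. By Proposition~\ref{cube} it
gives a field with Galois group $\PSL_2(\FF_{l^r})$, where $m\mid r$.
Lemma~\ref{orbit} with $n=e$ shows that $r\le Y^{1+o(1)}$. All these estimates
are uniform in the pair.

Suppose that $(N,\chi)$ and $(N',\chi')$ give the same field. The primes
different from $b$ and $l$ that ramify in it are exactly the divisors of $N$,
so $N=N'$. The two projective representations differ, up to conjugation, by an
automorphism of $\PSL_2(\FF_{l^r})$. Every such automorphism is a field
automorphism followed by conjugation in $\PGL_2(\FF_{l^r})$. Restricting to
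the inertia groups, we find an integer $\nu$ with $0\le\nu<e$ such that
$\chi'_{q_i}=\chi_{q_i}^{\pm l^\nu}$ for all $i$, with signs depending on $i$.
Thus each field arises from at most $2^je=Y^{o(1)}$ pairs.

We have found $Y^{2-\gamma-\varepsilon-o(1)}$ distinct fields, with exponents
at most $Y^{1+o(1)}$. Some exponent $r$ is therefore shared by at least
$Y^{1-\gamma-\varepsilon-o(1)}$ of them. As $1-\gamma-\varepsilon>0.7$, this
number exceeds $r^{0.7}$ for large $z$. Distinct Galois extensions with
non-abelian simple groups are linearly disjoint, and the theorem follows.
\qed

\begin{rem}
In Case~1 we have $q^{a-1}\mid l^r-1$, and $a$ may be arbitrarily large. So in
that case each single $q\in T$ serves for infinitely many $k$ prime to $t$.
\end{rem}

\begin{rem}
For $l\ge5$ and odd $r$, the group $\PSL_2(\FF_{l^r})$ has no element of order
$l-1$ or $l+1$. By the proof of Lemma~\ref{quad}(b), it is therefore never the
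projective image of a form of weight $2$ and level prime to $l$. This is why
weight $3$ enters the proof of Corollary~\ref{corodd}.
\end{rem}

\begin{rem}\label{limit}
Counting orbits excludes one prime at a time: a set of cardinality prime to
$6$ may be a union of orbits of lengths $2$ and $3$. The method thus does not
give $k$ prime to an arbitrary integer, let alone $k=1$. We also leave open
the problem, raised in~\cite{W}, of removing the ramification at $l$.
\end{rem}

\end{document}
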